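\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title{Rigidity and critical heights for correspondences on the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Ct}{\widetilde{C}}
\newcommand{\hcrit}{\hat{h}_{\mathrm{Crit}}}
\newcommand{\hmod}{h_{\mathrm{Mod}}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{abstract}
Ingram conjectured that variable-separated correspondences on $\PP^1$ in which every critical point has a preperiodic path are rigid and of bounded height, Latt\`es examples aside. We disprove both conjectures with an explicit family of bidegree $(4,3)$. We then show that the underlying theorems on rational functions do extend to arbitrary correspondences of bidegree $(d,e)$ with $d>e$, once those coming from algebraic groups are excluded. A family with constant multipliers is pulled back from a constant correspondence, which generalizes McMullen's theorem. The critical height, averaged over all paths, is commensurate with the moduli height. In particular, correspondences with finite postcritical set are rigid and of bounded height.
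\end{abstract}

\maketitle

\section{Introduction}

A \emph{correspondence} on $\PP^1$, over $\CC$ to begin with, is a reduced curve $C\subseteq\PP^1\times\PP^1$ with no horizontal or vertical component. Let $\Ct$ be its normalization, which may be disconnected, and let $x,y:\Ct\to\PP^1$ be the projections. We regard $\gamma\in\Ct$ as an \emph{edge} from $x(\gamma)$ to $y(\gamma)$, and study paths in the resulting directed graph, up to conjugacy by $\operatorname{PGL}_2$. The \emph{bidegree} of $C$ is $(d,e)=(\deg y,\deg x)$, and \emph{we assume throughout that $d>e$}. An edge is \emph{ramified} if $x$ or $y$ ramifies there. The endpoints $y(\gamma)$ of the ramified edges form the set $B(C)$ of \emph{critical values}, and a point is \emph{postcritical} if it lies on a path starting in $B(C)$. A cycle of unramified edges has a \emph{multiplier}, the product of the values of $dy/dx$ along it. The graph of a rational function has $e=1$, and these terms then have their usual meanings.

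Several theorems say that a rational function, unless it is a Latt\`es map, is controlled by its cycles and by its critical orbits. Thurston~\cite{dh} proved that postcritically finite maps do not move in families, and McMullen~\cite{mcmullen} deduced that the multipliers determine a map up to finitely many choices. Building on this, Benedetto, Ingram, Jones, and Levy~\cite{bijl} bounded the height of postcritically finite maps, and Ingram~\cite{duke} proved Silverman's conjecture~\cite{silverman} that the critical height is a moduli height (see also~\cite{gov}). Our aim is to determine what becomes of these statements when $e>1$.

Ingram~\cite{ingram} took up this question for \emph{variable-separated} correspondences $g(y)=f(x)$. He calls $a$ a critical point if it is critical for $f$, or if $f(a)$ is a critical value of $g$, and calls the correspondence \emph{postcritically constrained} (PCC) if some path from each critical point is preperiodic. For polynomials $f$ and $g$ he proved that PCC correspondences are rigid and of bounded height. For rational functions he conjectured the same, with Latt\`es examples as the only exceptions \cite[Conjectures~1.4 and~1.5]{ingram}. Our first result is that both conjectures are false.

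\begin{theorem}\label{th:example}
For every $t\in\CC\setminus\{-1,0,\frac12,1,2\}$, the correspondence
\begin{equation}\label{eq:example}
\frac{y^2\bigl(3t-(2t-1)y\bigr)}{3y+t-2}=\frac{x^3(2-x)}{2x-1}
\end{equation}
is irreducible and PCC, and is not a Latt\`es example. The family is not isotrivial, and its members with $t\in\QQ$ have unbounded height in moduli. There are families with the same properties in bidegree $(4^n,3^n)$ for every $n\geq1$.
\end{theorem}

The failure is not due to an overly narrow definition of Latt\`es examples. We call $C$ \emph{flat} if there is a non-zero rational differential $q=Q(z)\,dz^N$, with $N\geq1$, such that $y^*q/x^*q$ is constant on each component of $\Ct$. By Proposition~\ref{prop:flat}, this means that $C$ is obtained from affine relations on $\Gm$ or an elliptic curve by taking a finite quotient and pulling back. The flat rational functions are the power, Chebyshev, and Latt\`es maps. None of the correspondences in Theorem~\ref{th:example} is flat.

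One path from each critical point is thus too little information. The rest of the paper shows that the classical theorems survive when all paths are taken into account, with no need to separate the variables. We begin with McMullen's theorem. Let $K$ be an algebraic closure of $\CC(t)$, so that a correspondence over $K$ is an algebraic family over a curve. It is \emph{isotrivial} if it is conjugate over $K$ to a correspondence defined over $\CC$.

\begin{theorem}\label{th:mcmullen}
Let $C$ be a correspondence over $K$ which is neither flat nor isotrivial, and suppose that all of its multipliers lie in $\CC$. Then there is a rational function $\theta\in K(z)$ such that $(\theta\times\theta)(C)$ is a correspondence defined over $\CC$, of bidegree $(d_0,e_0)$ with $d_0<d$ and $e_0<e$.
\end{theorem}

Such pull-backs do occur. For instance, $y^2+t=(x^2+t)^2+1$ is not isotrivial, while its multipliers are roots of multipliers of $z^2+1$. Call $C$ \emph{primitive} if no non-constant $\theta$ lowers the bidegree in this way. An irreducible correspondence and its image have the same ratio $d/e$, so $C$ is primitive whenever it is irreducible and $\gcd(d,e)=1$. Write $\Lambda_n(C)$ for the finite set of multipliers of cycles of length $n$.

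\begin{theorem}\label{th:spectrum}
There is an $N=N(d,e)$ such that, among the primitive non-flat complex correspondences of bidegree $(d,e)$, at most $N$ conjugacy classes share the same list $\Lambda_1(C),\ldots,\Lambda_N(C)$.
\end{theorem}

Multiplier maps for correspondences have been studied by Gotou~\cite{gotou}, who bounds their degrees on the assumption that they are generically finite. Exchanging $x$ and $y$ extends Theorems~\ref{th:mcmullen} and~\ref{th:spectrum} to $d<e$.

We now turn to arithmetic. For $C$ defined over $\Qbar$, let $h(C)$ be the Weil height of its equation, and let $\hmod(C)$ be the infimum of $h$ on its conjugacy class. For $e=1$ this is commensurate with any ample height on moduli space \cite[p.~103]{silverman}. Set
\begin{equation}\label{eq:heights}
\hat h_C(a)=\lim_{n\to\infty}d^{-n}\sum_{a\to a_1\to\cdots\to a_n}h(a_n),\qquad
\hcrit(C)=\sum_{b\in B(C)}\hat h_C(b),
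\end{equation}
where the $e^n$ paths are counted with multiplicity. The function $\hat h_C$ is Autissier's canonical height~\cite{autissier}, an average of the heights of paths considered in~\cite{corr}.

\begin{theorem}\label{th:main}
There is a constant $c=c(d,e)>0$ such that every non-flat correspondence $C$ of bidegree $(d,e)$ over $\Qbar$ satisfies
\[c^{-1}\hmod(C)-c\leq\hcrit(C)\leq c\,\hmod(C)+c.\]
\end{theorem}

The critical height of~\cite{ingram} is built from an infimum over paths rather than an average, so Theorem~\ref{th:main} does not contain the main inequality of that paper. By Theorem~\ref{th:example}, no function vanishing on all PCC correspondences can satisfy Theorem~\ref{th:main}.

The formulas~\eqref{eq:heights} also make sense over $K$, and the geometric form of the theorem is a step in its proof.

\begin{theorem}\label{th:geometric}
A correspondence $C$ over $K$ with $\hcrit(C)=0$ is flat or isotrivial.
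\end{theorem}

Together these give corrected versions of the two conjectures.

\begin{theorem}\label{th:pcf}
A non-flat complex correspondence with finitely many postcritical points is conjugate to one defined over $\Qbar$, of height bounded in terms of $d$ and $e$. In each bidegree, only finitely many conjugacy classes of such correspondences are represented over number fields of a given degree.
\end{theorem}

None of these proofs uses Thurston's theorem. In Section~\ref{sec:mult} we show that a deformation which preserves the multipliers is locally trivial near a repelling cycle, unless there is an invariant affine structure. This dichotomy goes back to Sullivan~\cite{sullivan}. We obtain it from cycles accumulating on a homoclinic orbit, as Ji and Xie~\cite{jixie} do for rational functions. The passage from local to global, studied for maps by Buff and Epstein~\cite{buffepstein}, is a new problem here, because continuation along a multi-valued map has no reason to be single-valued. We show that each continuation is computed by more than half of the inverse branches, so that any two agree. Section~\ref{sec:ff} deduces Theorem~\ref{th:geometric}.

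The proofs in~\cite{bijl,duke} follow a critical orbit into an attracting cycle. For $e>1$ this gives information on just one of $e^n$ paths, and in Section~\ref{sec:global} we argue instead by induction on the dimension of the parameter space, using the Hodge index theorem. Section~\ref{sec:example} proves Theorem~\ref{th:example}, and can be read first. We leave open the case $d=e$, as well as the classification of all PCC families.

\section{Correspondences on the projective line}\label{sec:geom}

In this section the ground field is algebraically closed of characteristic $0$. We write $r_x(\gamma)$ and $r_y(\gamma)$ for the local degrees of the projections at an edge $\gamma$. A \emph{grand orbit} is a connected component of the graph of $C$, with directions ignored. We will repeatedly use the hypothesis $d>e$ in the following form.

\begin{lemma}\label{lem:degree}
No non-zero effective $\RR$-divisor $I$ on $\PP^1$ satisfies $x^*I=y^*I$.
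\end{lemma}

\begin{proof}
The two sides have degrees $e\deg I$ and $d\deg I$.
\end{proof}

An \emph{affine connection} is an object given in a local coordinate by a meromorphic function $\eta$, and pulled back by the rule
\begin{equation}\label{eq:connection}
\psi^*\eta=(\eta\circ\psi)\psi'+\psi''/\psi'.
\end{equation}

\begin{lemma}\label{lem:connection}
A correspondence is flat if and only if some rational affine connection $\eta$ on $\PP^1$ satisfies $x^*\eta=y^*\eta$. The flat correspondences of a given bidegree form a constructible set defined over $\QQ$.
\end{lemma}

\begin{proof}
If $q=Q\,dz^N$ witnesses flatness, take $\eta=Q'/(NQ)$. Conversely, suppose that $x^*\eta=y^*\eta$, and express $\eta$ in a local coordinate at $a\in\PP^1$. Let $\alpha(a)$ be $1$ plus its residue, and let $i(a)=\max\{m-1,0\}$, where $m$ is the order of its pole. Pulling back by a map of local degree $r$ multiplies both quantities by $r$. Lemma~\ref{lem:degree}, applied to $\sum i(a)[a]$, shows that all poles are simple.

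Along a grand orbit, $\alpha$ changes by positive rational factors. If $\alpha(a)\notin\QQ_{\geq0}$, then the grand orbit of $a$ consists of poles, so is finite, and the sum of $(\alpha(a')/\alpha(a))[a']$ over this orbit contradicts Lemma~\ref{lem:degree}. Hence
\begin{equation}\label{eq:alpha}
\alpha(a)\in\QQ_{\geq0}\quad\text{for all }a.
\end{equation}
Now $\eta=\sum_{a\neq\infty}(\alpha(a)-1)/(z-a)$, and for suitable $N$ we may take $Q=\prod_{a\neq\infty}(z-a)^{N(\alpha(a)-1)}$.

Finally, let $S=\{a:\alpha(a)\neq1\}$. An unramified edge ending in $S$ starts in $S$. The ramification divisors of $x$ and $y$ have degree bounded in terms of $d$ and $e$, so $d\,\#S\leq e\,\#S+O_{d,e}(1)$. This bounds the degree of $\eta$, and the existence of $\eta$ is therefore a constructible condition.
\end{proof}

The next proposition explains the exceptional class, although the later proofs do not depend on it. Related results on semi-invariant forms were obtained by Saha~\cite{saha}.

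\begin{proposition}\label{prop:flat}
A correspondence $C$ is flat if and only if there exist a group $G$, equal to $\Gm$ or an elliptic curve, a quotient $\pi:G\to G/\Gamma\subseteq\PP^1$ by a finite group of automorphisms of the curve $G$, and a non-constant rational function $\theta$, such that each component of $(\theta\times\theta)(C)$ is the closure of the image under $\pi\times\pi$ of a coset in $G\times G$.
\end{proposition}

\begin{proof}
Given such data, a power of the invariant differential of $G$ descends to $G/\Gamma$, and its pull-back by $\theta$ witnesses flatness.

Conversely, let $Y\to\PP^1$ be a connected cyclic cover on which $q=\omega^N$ for a $1$-form $\omega$. By~\eqref{eq:alpha} the poles of $\omega$ are simple. If $Y^\circ$ is their complement, then $\omega$ comes from an invariant form on the semiabelian Albanese variety of $Y^\circ$. Let $G$ be the quotient of this variety by the largest connected subgroup on which the form vanishes. We obtain $\iota:Y^\circ\to G$ with $\omega=\iota^*\omega_G$, where $\omega_G$ vanishes on no subgroup of positive dimension.

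Let $Z\subseteq Y^\circ\times Y^\circ$ be an irreducible curve above a component of $C$, and let $H$ be the smallest algebraic subgroup of $G\times G$ with a coset containing $(\iota\times\iota)(Z)$. For some $\kappa\neq0$, the form $\operatorname{pr}_2^*\omega_G-\kappa\operatorname{pr}_1^*\omega_G$ vanishes on $H$. Both projections $H\to G$ thus have finite kernel. They are surjective, so they are isogenies. In particular, on $Z$ we have a relation $m\iota(y)=\psi(\iota(x))+\tau$, with $m\geq1$, $\psi$ an isogeny, and $\tau\in G$.

Choose $Z$ with $\rho=\deg(y|_Z)/\deg(x|_Z)>1$. On a component of the curve of paths $a_0\to\cdots\to a_j$ for $Z$, we have $m^j\iota(a_j)=\psi^j(\iota(a_0))+\tau_j$. Comparing degrees onto the image curves gives
\[\deg(\psi^j\circ\iota)=\rho^j\deg(m^j\iota).\]
An isogeny maps a curve onto its image with degree at most the order of the stabilizer of that curve. The closure of $\iota(Y^\circ)$ therefore has infinite stabilizer, and is a coset. Since it generates $G$, we have $\dim G=1$. The deck group of $Y\to\PP^1$ acts on $G$, and $\iota$ descends to the required $\theta$.
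\end{proof}

\begin{lemma}\label{lem:three}
A non-flat correspondence has at least three postcritical points.
\end{lemma}

\begin{proof}
Let $P$ be the postcritical set. Then $y$ is branched only over $P$, and $x^{-1}(P)\subseteq y^{-1}(P)$. If $\#P\leq1$, then $y$ has degree $1$ on each component of $\Ct$, contradicting $d>e$. If $P=\{0,\infty\}$, then $y$ is a monomial in a suitable coordinate on each component, and so is $x$. In this case $dz/z$ witnesses flatness.
\end{proof}

Write the equation of $C$ as $F(X;Y)=\sum_jA_j(X_0,X_1)Y_0^jY_1^{e-j}$. The forms $A_j$ have degree $d$ and no common zero, so there are identities
\begin{equation}\label{eq:nullstellensatz}
X_i^{2d-1}=\sum_jG_{ij}A_j\qquad(i=0,1).
\end{equation}
Over $\Qbar$ or $K$, Cramer's rule lets us choose the $G_{ij}$ with coefficients of height $O(h(C)+1)$. The successors of $a$ are the roots of $F(a;Y)$, whence $\sum_{a\to b}h(b)=d\,h(a)+O(h(C)+1)$. By Tate's telescoping argument the limit in~\eqref{eq:heights} exists, and
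\begin{equation}\label{eq:tate}
\sum_{a\to b}\hat h_C(b)=d\,\hat h_C(a),\qquad \hat h_C(a)=h(a)+O_{d,e}(h(C)+1).
\end{equation}

We will need some terminology for families. A family of correspondences $C_t$ over a smooth irreducible affine variety $V$ is \emph{regular} if it is defined by a form $F$ with coefficients regular on $V$, the normalizations are the fibres of a smooth projective $V$-scheme $\widetilde{\mathcal C}$, and $B(C_t)=\{b_1(t),\ldots,b_s(t)\}$ for morphisms $b_i:V\to\PP^1$ with disjoint graphs. Every family becomes regular over a finite cover of a dense open subset of the base. If the generic fibre is not flat, Lemma~\ref{lem:three} allows us to arrange also that three postcritical points are morphisms on $V$ with disjoint graphs.

In a regular family the paths of length $n$ starting at $b_i$ form a finite flat $V$-scheme of degree $e^n$. Thus every such path in a fibre is a specialization of a generic one, and every postcritical point of the geometric generic fibre is a morphism $V'\to\PP^1$ on a normal finite cover $V'$ of $V$.

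\begin{lemma}\label{lem:descent}
Let $k_0\subseteq\CC$ be algebraically closed, and let $C$ be a complex correspondence with no conjugate defined over $k_0$. Then some conjugate of $C$ is defined over a field $k\supseteq k_0$, and becomes non-isotrivial under a $k_0$-embedding $k\to K$.
\end{lemma}

\begin{proof}
Choose a conjugate defined over an algebraically closed $k\subseteq\CC$ of least transcendence degree over $k_0$. Write $k=\overline{k_1(\tau)}$, with $k_1\supseteq k_0$ algebraically closed and $\tau\notin k_1$, and embed $k$ in $K$ over $k_1$ by $\tau\mapsto t$. This gives a family over a curve, defined over $k_1$, of which $C$ is a $k_1$-generic fibre. Were it isotrivial, all but finitely many fibres would be conjugate to one fibre defined over $k_1$. The exceptional set of parameters would be defined over $k_1$, so $C$ would have a conjugate over $k_1$, against the choice of $k$.
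\end{proof}

\section{Multipliers}\label{sec:mult}

We work over $\CC$, and start by recalling the equilibrium measure of a correspondence~\cite{dinh,dinhsibony}. Let $\omega$ be spherical area, of total mass $1$, and put $C^*=x_*y^*$. Then $d^{-1}C^*\omega=\omega+dd^cu$ with $u$ continuous, and $C^*$ has norm $e$ on continuous functions. So the measures $\omega_n=d^{-n}(C^*)^n\omega$ converge to a probability measure $\mu$ with continuous potentials, and $C^*\mu=d\cdot\mu$. In particular $\mu$ has no atoms, and an edge ending in $J=\operatorname{supp}\mu$ starts in $J$.

For smooth $\chi$, put $\chi_n=d^{-n}(y_*x^*)^n\chi$. By the Cauchy--Schwarz inequality, the Dirichlet integral of $\chi_n$ is $O((e/d)^n)$. Since $\int\chi_n\,\omega=\int\chi\,\omega_n$, the Poincar\'e inequality gives
\begin{equation}\label{eq:equi}
\chi_n(w)\to\int\chi\,d\mu\quad\text{for almost every }w.
\end{equation}

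A \emph{branch of order $n$} on a domain $W$ is a path of $n$ unramified edges which ends at $w\in W$ and depends holomorphically on $w$. We denote it by the locally injective function $\psi$ giving its starting point. Two branches which give the same path at one point coincide, so there are at most $d^n$ of them.

Fix $\ell\geq1$ with $\#B(C)\sum_{j\geq\ell}(e/d)^j<1/10$. Let $\Sigma$ be the finite set consisting of $\infty$ and the endpoints of the paths of length less than $\ell$ from $B(C)$. A \emph{slit plane} is the complement in $\CC$ of disjoint parallel closed rays, one from each finite point of $\Sigma$. Slit planes are simply connected. For all but countably many directions, the slit plane has full $\mu$-measure and contains two prescribed points of $\CC\setminus\Sigma$. The following is a version of Lyubich's construction of inverse branches~\cite{lyubich}, adapted to correspondences in~\cite{dinh}.

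\begin{lemma}\label{lem:majority}
Let $W$ be a slit plane, let $A\subseteq W$ be compact, and let $U$ be open with $\mu(U)>9/10$. For all large $n$, more than $d^n/2$ branches of order $n$ on $W$ map $A$ into $U$.
\end{lemma}

\begin{proof}
A branch of order $j$ on $W$ extends to $d$ branches of order $j+1$ unless its image meets $B(C)$. Each branch whose image does so contains a path of length $j$ from $B(C)$, and different branches contain different paths. There are thus at most $\#B(C)e^j$ of these, and none if $j<\ell$. Hence there are at least $9d^n/10$ branches of order $n$.

At most $e^n$ paths of length $n$ start at any point, so $\sum_\psi\int_W\psi^*\omega\leq e^n$. It follows that at least $8d^n/10$ branches satisfy $\int_W\psi^*\omega\leq10(e/d)^n$. Call these \emph{small}. By Zalcman's lemma, the spherical derivatives of holomorphic maps whose areas tend to $0$ tend locally uniformly to $0$. So the diameter of $\psi(A)$ tends to $0$ with $n$, uniformly over small branches.

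We may enlarge $A$ so that $\omega(A)>9/10$. Choose an open set $U'$, relatively compact in $U$, with $\mu(U')>9/10$. For large $n$ we have $\omega_n(U')>9/10$. Pick $w$ at random according to $\omega$, and then one of the $d^n$ paths ending at $w$. Its starting point has law $\omega_n$. With probability at least $6/10$, the point $w$ lies in $A$ and the path follows a small branch and starts in $U'$. At least $6d^n/10$ small branches therefore have $\psi(A)\cap U'\neq\emptyset$, and for large $n$ these map $A$ into $U$.
\end{proof}

We come to the main analytic step. Dots denote derivatives in the parameter, and $F(x,y)$ is the affine equation of the correspondence.

\begin{proposition}\label{prop:infinitesimal}
Let $C_t$ be a regular family over a curve, with $t$ a local coordinate, and let $C=C_0$. Suppose that every repelling cycle of $C$ through a point of $J$ has constant multiplier as $t$ varies. Then either $C$ is flat, or there is a $v\in\CC(z)$ with
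\begin{equation}\label{eq:vector}
\dot F+v(x)F_x+v(y)F_y=0\quad\text{on }C.
\end{equation}
Moreover, infinitely many points lie on repelling cycles of $C$.
\end{proposition}

\begin{proof}
On compact sets, a branch $\psi$ of $C$ continues to a branch $\psi_t$ of $C_t$ for small $t$. We let branches act on functions either by~\eqref{eq:connection} or by
\begin{equation}\label{eq:lift}
\psi^*v=(v\circ\psi-\dot\psi)/\psi'.
\end{equation}
Both rules are compatible with composition. The second describes the pull-back of the vector field $\partial_t+v\partial_z$, and~\eqref{eq:vector} says that $\psi^*v=v$ for all branches of order $1$. In view of Lemma~\ref{lem:connection}, we must find a rational function $\sigma$ which is invariant under all branches for one of the two rules.

\emph{Step 1: a local invariant.} Let $U$ be a simply connected domain, relatively compact in a slit plane, with $\mu(U)>9/10$. Lemma~\ref{lem:majority} gives a branch $\phi$ with $\phi(\overline U)\subseteq U$. Its iterates converge on $U$ to a fixed point $p$, which lies in $J$ because $U$ meets $J$. Hence $\lambda=\phi_t'(p_t)$ is independent of $t$, and $0<|\lambda|<1$. The Koenigs function $\zeta_t=\lim\lambda^{-n}(\phi_t^n-p_t)$ is holomorphic in both variables, locally injective on $U$, and satisfies $\zeta_t\circ\phi_t=\lambda\zeta_t$.

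Let $\Psi$ be the set of germs at $p$ of branches, of any order, with $\psi(p)\in U$. For $\psi\in\Psi$ put $\hat\psi_t=\zeta_t\circ\psi_t\circ\zeta_t^{-1}$, where $\zeta_t^{-1}$ is the local inverse taking $0$ to $p_t$. Let $\Psi^*$ be the subset on which $\hat\psi(0)\neq0$. Applying Lemma~\ref{lem:majority} to the complements of closed discrete subsets of $U$, we see that $\{\psi(p):\psi\in\Psi^*\}$ is infinite.

Fix $\psi\in\Psi^*$, and let $u_t(s)$ be the inverse at $0$ of $s=u/\hat\psi_t(u)$. For large $n$, the branch $\phi_t^n\circ\psi_t$ has an attracting fixed point with coordinate $\zeta_t=u_t(\lambda^n)$. These points are distinct, which proves the last assertion of the proposition. At $t=0$ they attract $p$, and so lie in $J$. Their multipliers are the values at $s=\lambda^n$ of
\[\frac{u\hat\psi_t'(u)}{\hat\psi_t(u)}\bigg|_{u=u_t(s)}=1-\frac{u_t(s)}{su_t'(s)}.\]
By the hypothesis and the identity theorem, this function of $s$ is independent of $t$. Therefore $u_t=\beta(t)u_0$ with $\beta(0)=1$, or equivalently $\hat\psi_t(u)=\beta(t)\hat\psi(u/\beta(t))$. With $c(\psi)=\dot\beta(0)$, we obtain
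\begin{equation}\label{eq:scaling}
\partial_t\hat\psi_t|_{t=0}=c(\psi)\bigl(\hat\psi-u\hat\psi'\bigr).
\end{equation}

Now take $\psi_1,\psi_2\in\Psi^*$. For large $n$ the germ $\psi_3=\psi_1\circ\phi^n\circ\psi_2$ lies in $\Psi^*$, and $\hat\psi_3(u)=\hat\psi_1(w)$ with $w=\lambda^n\hat\psi_2(u)$. Write $c_i=c(\psi_i)$. The chain rule and~\eqref{eq:scaling} give
\[\frac{c_1-c_3}{\lambda^n}\cdot\frac{\hat\psi_1(w)}{\hat\psi_1'(w)}+(c_2-c_1)\hat\psi_2(u)+(c_3-c_2)u\hat\psi_2'(u)=0.\]
Setting $u=0$ shows that $(c_1-c_3)/\lambda^n$ converges as $n\to\infty$. Hence $c_3\to c_1$, and for each small $u$ the first term tends to $(c_1-c_2)\hat\psi_2(0)$. In the limit,
\[(c_1-c_2)\bigl(\hat\psi_2(0)-\hat\psi_2(u)+u\hat\psi_2'(u)\bigr)=0.\]
Thus $c_1=c_2$ or $\hat\psi_2''=0$.

If $c$ is not constant on $\Psi^*$, it follows that $\hat\psi$ is affine for every $\psi\in\Psi^*$. We then take $\sigma=\zeta''/\zeta'$, with the rule~\eqref{eq:connection}. If $c$ is constant, replace $\zeta_t$ by $\exp(-ct)\zeta_t$, which makes the left side of~\eqref{eq:scaling} vanish. We then take $\sigma=-\dot\zeta/\zeta'$, with the rule~\eqref{eq:lift}. In either case $\sigma$ is holomorphic on $U$, and invariant under $\phi$ and under $\Psi^*$. For $\psi\in\Psi$ and $\psi_1\in\Psi^*$ we have $\psi_1\circ\phi^n\circ\psi\in\Psi^*$ for large $n$, and so
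\begin{equation}\label{eq:local}
\psi^*\sigma=\sigma\text{ near }p,\quad\text{for every }\psi\in\Psi.
\end{equation}

\emph{Step 2: continuation.} Let $W$ be a slit plane containing $p$, and let $A\subseteq W$ be a compact set whose interior is connected and contains $p$. If a branch $\psi$ on $W$ maps $A$ into $U$, then by~\eqref{eq:local} the function $\psi^*\sigma$ continues the germ of $\sigma$ at $p$ to the interior of $A$. Such branches exist, so the germ continues to a holomorphic function $\sigma_W$ on $W$. Moreover, near any $a\in W$ and for all large $n$, we have $\sigma_W=\psi^*\sigma$ for more than $d^n/2$ germs of branches of order $n$ with $\psi(a)\in U$.

Suppose that $W'$ is another slit plane containing $p$ and $a$. There are at most $d^n$ germs of branches at $a$, so one of them serves for both $W$ and $W'$, and $\sigma_W=\sigma_{W'}$ near $a$. Hence $\sigma$ extends to a single-valued holomorphic function on $\CC\setminus\Sigma$. Each point of this set has a germ of a branch into $U$ which preserves $\sigma$.

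Choose $\psi_0\in\Psi$ such that no predecessor of $a=\psi_0(p)$ lies in $\Sigma$. Let $\psi$ be any of the $d$ branches of order $1$ at $a$, and let $\psi_1$ be a branch at $\psi(a)$, into $U$, which preserves $\sigma$. Both $\psi_0$ and $\psi_1\circ\psi\circ\psi_0$ preserve $\sigma$, by~\eqref{eq:local}. Hence so does $\psi$. By analytic continuation on each component of $\Ct$, the function $\sigma$ is invariant under all branches. For either rule this is an identity
\begin{equation}\label{eq:relation}
\sigma\circ y=R_1\cdot(\sigma\circ x)+R_2,
\end{equation}
with $R_1,R_2$ rational functions on $\Ct$, and $R_1$ vanishing on no component.

\emph{Step 3: rationality.} Let $E\subseteq\Sigma$ be the set of essential singularities of $\sigma$, and suppose that it is non-empty. By~\eqref{eq:relation} it is a union of grand orbits. Give an edge the weight $r_y/r_x$, or the reciprocal if it is traversed backwards. If the weights had product $1$ along every closed walk in $E$, we could construct a divisor supported on $E$ contradicting Lemma~\ref{lem:degree}. So some closed walk, based at $a\in E$ say, has product $\rho<1$.

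Let $\xi$ be a local coordinate at $a$. Following the walk and using~\eqref{eq:relation}, we find for each small $\xi\neq0$ a point $\xi'$ with
\[\log|\xi'|=\rho\log|\xi|+O(1),\qquad \log^+|\sigma(\xi)|\leq\log^+|\sigma(\xi')|+O(\log|\xi|^{-1}).\]
Let $m(T)$ be the maximum of $\log^+|\sigma|$ on $\exp(-T)\leq|\xi|\leq r_0$, for a small fixed $r_0$, and let $\rho<\rho'<1$. Then $m(T)\leq m(\rho'T)+O(T)$ for large $T$, and so $m(T)=O(T)$. Thus $a$ is at worst a pole. This contradiction shows that $\sigma$ is rational.
\end{proof}

We next integrate the vector field. A correspondence $C$ over $K$ extends to a regular family over a curve $S$, all defined over a countable algebraically closed field $k_0\subseteq\CC$. We call $t_1\in S(\CC)$ \emph{generic} if it is not in $S(k_0)$.

\begin{proposition}\label{prop:integral}
Let $C$ be a correspondence over $K$, neither flat nor isotrivial, which satisfies the hypothesis of Proposition~\ref{prop:infinitesimal} at a generic parameter. Then there is a $\theta$ as in Theorem~\ref{th:mcmullen}, and it has a critical value outside $\PP^1(\CC)$.
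\end{proposition}

\begin{proof}
Evaluation at a generic $t_1$ identifies the algebraic closure $K_0\subseteq K$ of $k_0(S)$ with a subfield of $\CC$. The fibre at $t_1$ is therefore not flat, and~\eqref{eq:vector} has a rational solution over $\CC$. By the Nullstellensatz it has a solution $v\in K_0(z)$. Consider the derivation $\partial=\partial_t+v\partial_z$ of $K(z)$.

A point $p$ on a repelling cycle of this fibre is an isolated periodic point, and so is defined over $K_0$. If $p$ is finite and not a pole of $v$, then~\eqref{eq:lift} shows that $v(p)-\dot p$ is unchanged on multiplication by the multiplier. Hence $\dot p=v(p)$. After replacing $S$ by a cover, $\partial$ thus defines a foliation of $S\times\PP^1$ with infinitely many invariant algebraic curves. By Jouanolou's theorem~\cite{jouanolou}, such a foliation has a non-constant rational first integral.

Recall that a differential field is linearly disjoint, over its own constants, from the constants of any differential extension. The constants of $K(z)$ are thus linearly disjoint from $K$ over $\CC$, and by L\"uroth's theorem they form a field $\CC(\theta)$.

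Let $C_i$ be a component of $C$, of bidegree $(d_i,e_i)$. By~\eqref{eq:vector}, the two copies of $\partial$ on $K(x)$ and $K(y)$ extend to the same derivation of $K(C_i)$. Its field of constants $k_i$ contains $\theta(x)$ and $\theta(y)$. Put
\[e_i'=[k_i:\CC(\theta(x))],\qquad d_i'=[k_i:\CC(\theta(y))].\]
Linear disjointness gives $e_i'=[K(x)k_i:K(x)]$, so that $e_i'$ divides $e_i$. Likewise $d_i'$ divides $d_i$, and
\[\frac{e_i}{e_i'}=\frac{[K(C_i):Kk_i]}{\deg\theta}=\frac{d_i}{d_i'}.\]
In particular $C'=(\theta\times\theta)(C)$ is defined over $\CC$, and has bidegree at most $(\sum d_i',\sum e_i')$.

Let $R$ be the set of critical values of $\theta$ outside $\PP^1(\CC)$. If $R$ were empty, the cover $\theta$ would be defined over $\CC$, since finite covers with a given branch locus are unchanged by an extension of algebraically closed fields of characteristic $0$. After a conjugacy we would have $\theta\in\CC(z)$. Then $C$, a union of components of $(\theta\times\theta)^{-1}(C')$, would be defined over $\CC$. So $R\neq\emptyset$.

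It remains to exclude the possibility that $e_i'=e_i$ and $d_i'=d_i$ for all $i$. Let $\Gamma$ be the disjoint union of the complex curves with function fields $k_i$. In this case $\theta(x)$ and $\theta(y)$ define maps $x_0,y_0:\Gamma\to\PP^1$ of degrees $e$ and $d$, and $\Ct\to\Gamma$ is the normalized pull-back of $\theta$ along either one. These maps are unramified at the points of $\Gamma(K)\setminus\Gamma(\CC)$. The critical values of $\Ct\to\Gamma$ among those points therefore form the set $x_0^{-1}(R)=y_0^{-1}(R)$, and $e\,\#R=d\,\#R$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mcmullen}]
Every repelling cycle at a generic parameter comes from a cycle over $K$, and so has constant multiplier. Apply Proposition~\ref{prop:integral}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spectrum}]
The flat or imprimitive correspondences form a countable union of constructible sets defined over $\QQ$. Let $C$ lie outside this union, and let $k_0$ be the algebraic closure of the field generated by its multipliers. Then $C$ has a conjugate over $k_0$. Otherwise, Lemma~\ref{lem:descent} would produce a primitive, non-flat, non-isotrivial correspondence over $K$ with multipliers in $k_0$, contradicting Theorem~\ref{th:mcmullen}.

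Hence, for some $n$, the coefficients of a conjugate of $C$ satisfy monic equations whose coefficients are rational functions over $\QQ$ in the elementary symmetric functions of the sets $\Lambda_1(C),\ldots,\Lambda_n(C)$. Consider all correspondences for which these sets have the same cardinalities as for $C$, the rational functions are defined, and some conjugate satisfies the resulting equations. They form a constructible set containing $C$, in which boundedly many conjugacy classes share each list $\Lambda_1,\ldots,\Lambda_n$.

Only countably many sets arise in this way, and together with the flat and imprimitive loci they cover the parameter space. Over $\CC$, a countable cover by constructible sets has a finite subcover. The theorem follows.
\end{proof}

\section{Heights over function fields}\label{sec:ff}

In this section we prove Theorem~\ref{th:geometric}. For a rational function, vanishing of the critical height makes the critical orbits into normal families. Here the critical paths are algebraic functions of growing degree, so we apply Montel's theorem to backward paths instead. The idea of using graphs which avoid the postcritical set appears, for endomorphisms, in~\cite{bbd}.

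\begin{lemma}\label{lem:stable}
Let $C$ be a non-flat correspondence over $K$ with $\hcrit(C)=0$. Then the hypothesis of Proposition~\ref{prop:infinitesimal} holds at every generic parameter $t_1$.
\end{lemma}

\begin{proof}
Let $\mu$ and $J$ refer to $C_{t_1}$, and fix a repelling cycle through $p(t_1)\in J$. After passing to a cover of $S$ and deleting finitely many points of $S(k_0)$, we may assume that the cycle continues to an unramified cycle through $p(t)$ for all $t\in S$, and that three postcritical points are morphisms on $S$ with disjoint graphs. Let $\lambda(t)$ be the multiplier, and let $\phi_t$ be the germ at $p(t)$ of the branch which runs once backwards around the cycle. Suppose that $\lambda$ is not constant. Then $|\lambda|<1$ on a non-empty open subset of $S$.

Take a small linearization disk for $\phi_{t_1}$. Since $p(t_1)\in J$ and $\mu$ has no atoms, the disk contains a compact annulus $A\not\ni p(t_1)$ whose interior has positive measure. By~\eqref{eq:equi}, there are $\delta>0$ and $w\in\CC$, not postcritical for $C_{t_1}$, such that for large $n$ at least $2\delta d^n$ paths of length $n$ for $C_{t_1}$ go from $A$ to $w$.

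By~\eqref{eq:tate}, every postcritical point of $C$ has canonical height $0$, and so these points have bounded Weil height. None of them equals the constant $w$. Counting the preimages of $w$ on the curves which parametrize paths from the critical values, we obtain a constant $c$ such that, for all $j$,
\begin{equation}\label{eq:count}
\#\{(t,P):t\in S,\ P\text{ a path of length }j\text{ from }B(C_t)\text{ to }w\}\leq ce^j.
\end{equation}
Choose $\ell$ with $c\sum_{j\geq\ell}(e/d)^j<\delta$. Let $\Delta\subseteq S$ be a simply connected domain which contains $t_1$ and a point $t_2$ with $|\lambda(t_2)|<1$, and which avoids the finitely many parameters occurring in~\eqref{eq:count} with $j<\ell$.

Consider paths of unramified edges which end at $w$ and depend holomorphically on $t\in\Delta$. Two of these which agree at one parameter coincide. Each extends backwards in $d$ ways, unless its starting point meets $B(C_t)$ for some $t\in\Delta$. By~\eqref{eq:count}, there are at least $(1-\delta)d^n$ of length $n$, and for large $n$ at least $\delta d^n$ of them start in $A$ at $t=t_1$. Let $P_m(t)$ be the set of endpoints of paths of length at most $m$ from $B(C_t)$. By~\eqref{eq:count} again, only $O_m(e^n)$ of our paths start in $P_m(t)$ for some $t$. Taking $n$ large, we find for each $m$ a holomorphic map
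\[w_m:\Delta\to\PP^1,\qquad w_m(t_1)\in A,\qquad w_m(t)\notin P_m(t)\text{ for all }t\in\Delta.\]

Fix $j\geq0$. For $m$ large, the germ $\phi_t^j(w_m(t))$ at $t_1$ continues to a holomorphic map $w_{m,j}$ on $\Delta$ which avoids the three marked postcritical points, because $w_m$ avoids $P_m$. By Montel's theorem, all of these maps together form a normal family. A diagonal argument gives limits $u_j=\lim_m w_{m,j}$ along a common subsequence, and $\{u_j\}$ is again normal. By equicontinuity we have $u_j(t)=\phi_t^j(u_0(t))$ for all $j$ on a fixed neighbourhood of $t_1$. Hence $u_j\to p$ there, and so locally uniformly on $\Delta$.

On a relatively compact subdomain containing $t_1$ and $t_2$, the identity $u_{j+1}(t)=\phi_t(u_j(t))$ now makes sense for large $j$, and it holds by analytic continuation. For $t$ near $t_2$ the point $p(t)$ is repelling for $\phi_t$, so convergence forces $u_j(t)=p(t)$ for some $j$. One $j$ works for uncountably many $t$, and then $u_j=p$ identically. This contradicts $u_j(t_1)\in\phi_{t_1}^j(A)$.
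\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:geometric}]
Suppose that $\hcrit(C)=0$, and that $C$ is neither flat nor isotrivial. By Lemma~\ref{lem:stable} and Proposition~\ref{prop:integral}, there is a $\theta$ such that $C'=(\theta\times\theta)(C)$ is defined over $\CC$, and $\theta$ has a critical point $a$ with $\theta(a)\notin\PP^1(\CC)$. Let $\mathcal O$ be the grand orbit of $a$. Every edge in $\mathcal O$ maps to a non-constant $K$-point of the normalization of $C'$, and $h\circ\theta>0$ on $\mathcal O$.

If such an edge $\gamma$ lies on a component of $C$ of bidegree $(d_i,e_i)$, then its image lies on a constant curve whose projections have degrees in the same ratio. Thus $h(\theta(y(\gamma)))=(d_i/e_i)h(\theta(x(\gamma)))$. Summing over edges gives $\sum_{a'\to b}h(\theta(b))=d\,h(\theta(a'))$ for $a'\in\mathcal O$. Since $h\circ\theta=(\deg\theta)h+O(1)$, we conclude that
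\[\hat h_C=\frac{h\circ\theta}{\deg\theta}>0\quad\text{on }\mathcal O.\]

So $\mathcal O$ contains no critical value, and all of its edges are unramified. Their images in $C'$ are unramified too, being non-constant. It follows that $\theta$ has the same local degree at both ends of each edge in $\mathcal O$. Then $\mathcal O$ consists of critical points of $\theta$, and is finite. The divisor $\sum_{a'\in\mathcal O}[a']$ contradicts Lemma~\ref{lem:degree}.
\end{proof}

\section{Global heights}\label{sec:global}

Theorem~\ref{th:geometric} says that the critical height has positive degree on curves in moduli. To bound it from below over $\Qbar$, we need positive volume on subvarieties of every dimension. We use limits of nef divisors, in the manner of Yuan and Zhang~\cite{yzadelic}, and set up the little that is required directly. We refer to~\cite{laz} for the standard facts on positivity.

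Let $V$ be a smooth irreducible affine variety of dimension $n\geq1$ over $\Qbar$, carrying a regular family. Choose a normal projective compactification $X$, with an effective ample Cartier divisor $D$ whose support is $X\setminus V$. A \emph{model} is a normal projective variety, generically finite over $X$, with function field inside a fixed algebraic closure of $\Qbar(V)$. We identify $\QQ$-Cartier divisors on models with their pull-backs, and divide intersection numbers by the degree over $X$. Note that $D$ is nef and big on every model.

A \emph{nef limit} $N$ is a sequence of nef divisors $N_m$, on models with a common function field, such that
\[-\epsilon_mD\leq N_{m'}-N_m\leq\epsilon_mD\quad(m'\geq m)\]
for some positive rationals $\epsilon_m\to0$. Intersection numbers of nef divisors are monotone in each argument, so they converge and define intersection numbers of nef limits. We extend these linearly to the real vector space $\mathcal N$ spanned by nef limits, which contains all divisors on models.

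Let $Z$ be a prime divisor on a normal finite cover $V'$ of $V$. It is not contained in $D$, so nef limits with function field $\Qbar(V')$ restrict, up to linear equivalence, to $Z$. We write $(\,\cdot\,|Z)$ for the intersection number of $n-1$ such restrictions. The following lemma is a variant of the relation between restricted volumes and derivatives of the volume~\cite{bfj}.

\begin{lemma}\label{lem:restrict}
Let $\Omega$ be a linear combination of products of $n-1$ nef limits with function field $\Qbar(V')$. If $\Omega\cdot Y=0$ for every divisor $Y$ on every model, then $(\Omega|Z)=0$.
\end{lemma}

\begin{proof}
We work on smooth models with function field $\Qbar(V')$ on which $Z$ appears as a divisor, and suppress the normalizing degree. The closures $\overline Z$ of $Z$ in these models form a decreasing net of divisors. It suffices to show that $\Omega\cdot\overline Z\to(\Omega|Z)$ for all $\Omega$. The limit exists for products of nef limits, and both sides are multilinear. By polarization we need only prove
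\begin{equation}\label{eq:inf}
\inf N^{n-1}\cdot\overline Z=(N^{n-1}|Z)
\end{equation}
for nef limits $N$ with $\kappa=N^n>0$. The left side is at least the right, since this is so for each $N_m$.

Fix $m$, put $\epsilon=\epsilon_m$, and choose a smooth model $X_0$ carrying $N_m$. Let $Z_0$ be the closure of $Z$ in $X_0$, and choose $H$ with both $H$ and $H+Z_0$ very ample. For small rational $\tau>0$ put
\[Y=\max\{Z_0-(2\epsilon/\tau)D,\,0\},\qquad w=(N_m+\epsilon D+\tau H)^{n-1}\cdot Z_0.\]
The maximum is taken valuation by valuation. It is an effective $\QQ$-Cartier divisor on a blow-up of $X_0$, with multiplicity $1$ along $Z$, and so $Y\geq\overline Z$ on a suitable model.

Let $m'\geq m$, let $r$ be sufficiently divisible, and let $s$ be a rational function with $\operatorname{div}(s)+rN_{m'}\geq0$. Then $s$ is a section of $r(N_m+\epsilon D)$ on $X_0$. If this section vanishes to order $r\tau$ along $Z_0$, then $\operatorname{div}(s)+rN_{m'}\geq r\tau Z_0-2r\epsilon D$, and so $s$ is a section of $r(N_{m'}-\tau Y)$. The number of linear conditions imposed by this vanishing is at most
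\[\sum_{0\leq i<r\tau}h^0\bigl(Z_0,r(N_m+\epsilon D)-iZ_0\bigr)\leq r\tau\,h^0\bigl(Z_0,r(N_m+\epsilon D+\tau H)\bigr).\]
Hence $\vol(N_{m'}-\tau Y)\geq N_{m'}^n-n\tau w$, which is positive for small $\tau$ and large $m'$.

For $P$ big and $Q$ nef, the Khovanskii--Teissier inequality and Fujita approximation give $P\cdot Q^{n-1}\geq\vol(P)^{1/n}(Q^n)^{(n-1)/n}$. Apply this with $P=N_{m'}-\tau Y$ and $Q=N_{m'}$, and let $m'\to\infty$. The result is
\[N^{n-1}\cdot Y\leq\frac{\kappa}{\tau}\Bigl(1-\bigl(1-n\tau w/\kappa\bigr)^{1/n}\Bigr).\]
Letting $\tau\to0$ bounds the infimum in~\eqref{eq:inf} by $(N_m+\epsilon_mD)^{n-1}\cdot Z_0$. This tends to $(N^{n-1}|Z)$ as $m\to\infty$.
\end{proof}

We now attach a nef limit to each point $a=[a_0:a_1]$ over the algebraic closure of $\Qbar(V)$. For a non-zero tuple $u$ of rational functions, let $[u]=-\min_i\operatorname{div}(u_i)$, again valuation by valuation. On a suitable model this is a base-point-free divisor, and its class depends only on the projective point $u$. Taking iterated resultants of $F$ gives a form $F_m(a;Y)$, of degree $e^m$ in $Y$, whose roots are the endpoints of the paths of length $m$ from $a$. Identifying it with its tuple of coefficients, put
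\[L_{a,m}=d^{-m}[F_m(a;Y)].\]
By Gauss's lemma, $d^mL_{a,m}$ is the sum of the divisors of those endpoints, for a suitable choice of homogeneous coordinates. The identities~\eqref{eq:nullstellensatz} can be solved with coefficients regular on $V$, so $-cD\leq[F(a;Y)]-d[a]\leq cD$ with $c$ independent of $a$. Consequently
\begin{equation}\label{eq:cauchy}
-c(e/d)^mD\leq L_{a,m+1}-L_{a,m}\leq c(e/d)^mD.
\end{equation}
Thus $L_a=(L_{a,m})$ is a nef limit, and $\sum_{a\to b}L_b$ is numerically equivalent to $dL_a$. The construction commutes with restriction to subvarieties. Set $M=\sum_{i=1}^sL_{b_i}$.

The next proposition is the heart of the section. Its use of the equality case of the Hodge index theorem is in the spirit of~\cite{yzhodge}.

\begin{proposition}\label{prop:big}
Suppose that no fibre of the family over $V$ is flat, and that each conjugacy class occurs at only finitely many points of $V$. Then $M^n>0$.
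\end{proposition}

\begin{proof}
The assertion is unaffected by shrinking $V$ or passing to a finite cover, so we assume that three postcritical points are morphisms on $V$ with disjoint graphs. If $n=1$, then $\deg M$ is a positive multiple of the critical height over $K$, and Theorem~\ref{th:geometric} applies. Let $n\geq2$, and suppose that $M^n=0$. By induction,
\begin{equation}\label{eq:induction}
(M^{n-1}|Z)>0
\end{equation}
for every prime divisor $Z$ on every normal finite cover of $V$.

Define $\langle P,Q\rangle=P\cdot Q\cdot M^{n-2}$ on $\mathcal N$. Then $\langle M,M\rangle=0$. Also $\langle M,D\rangle>0$ by~\eqref{eq:induction}, because a multiple of $D$ is linearly equivalent to an effective divisor meeting $V$. Hence $M+D$ has positive square. The Hodge index inequality passes to the limit, and shows that the form is negative semidefinite on the orthogonal complement of $M+D$.

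Let $a$ be a postcritical point of the geometric generic fibre. For some $j$, the class $d^jM$ is the sum of $L_a$ and other nef limits. It follows that $\langle L_a,M\rangle=\langle L_a,L_a\rangle=0$. Put
\[c_a=\langle L_a,D\rangle/\langle M,D\rangle\geq0.\]
Then $L_a-c_aM$ has square $0$ and is orthogonal to $M+D$, and so it is orthogonal to all of $\mathcal N$. By Lemma~\ref{lem:restrict},
\[(L_a\cdot M^{n-2}|Z)=c_a(M^{n-1}|Z)\]
for every prime divisor $Z$ on a finite cover over which $a$ is defined. If two postcritical points $a,a':V'\to\PP^1$ agree at a point, then they agree along some prime divisor $Z$, and $L_a$ and $L_{a'}$ have the same restriction to $Z$. In view of~\eqref{eq:induction}, we have shown that
\begin{equation}\label{eq:disjoint}
c_a\neq c_{a'}\quad\Longrightarrow\quad a\text{ and }a'\text{ agree at no point of }V'.
\end{equation}

Now $\sum_ic_{b_i}=1$, and $\sum_{a\to b}c_b=d\,c_a$ is a sum of $e$ terms. So there is a path $a_0\to a_1\to\cdots$ from a critical value with
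\begin{equation}\label{eq:growth}
c_{a_j}\geq(d/e)^jc_{a_0}>0.
\end{equation}
By~\eqref{eq:disjoint} there is a $j_0$ such that, for $j\geq j_0$, the point $a_j$ never meets a critical value or one of the three marked postcritical points. Let $V_j$ be the normalization of $V$ in the field of definition of the first $j$ edges. For $j\geq j_0$ the next edge is unramified in every fibre, as its endpoint avoids the critical values. It therefore lies in the \'etale locus of $x:\widetilde{\mathcal C}\to V\times\PP^1$, and $V_{j+1}\to V_j$ is \'etale. Moreover, the cross-ratio $u_j$ of $a_j$ with the three marked points is a morphism $V_j\to\PP^1\setminus\{0,1,\infty\}$.

Extend scalars to $\CC$, and let $S\subseteq V_{j_0}$ be the smooth curve cut out by $n-1$ very general members of a very ample multiple of $D$. If $S'\to S$ is a finite \'etale cover of degree $r$, the Riemann--Hurwitz formula shows that any morphism $S'\to\PP^1\setminus\{0,1,\infty\}$ has degree at most $|\chi(S')|=r|\chi(S)|$. We apply this to $u_j$ on the preimage of $S$ in $V_j$. The normalized degree of $u_j$ is bounded independently of $j$, and hence so is that of $a_j$. In other words $[a_j]\cdot D^{n-1}$ is bounded, and by~\eqref{eq:cauchy} so is $L_{a_j}\cdot D^{n-1}$.

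Since $D$ is big, some multiple of it exceeds every $M_m$ up to $\QQ$-linear equivalence. Hence $\langle L_{a_j},D\rangle=O(L_{a_j}\cdot D^{n-1})$ is bounded, contradicting~\eqref{eq:growth}.
\end{proof}

From here, the passage to a height inequality follows the pattern of~\cite{dgh,yzadelic}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
One end of each ramified edge is a root of a discriminant of $F$, and the two ends satisfy $F=0$. So the critical values have height $O(h(C)+1)$, and $\hcrit(C)=O(h(C)+1)$ by~\eqref{eq:tate}. Since $\hcrit$ is a conjugacy invariant, the upper bound follows.

For the lower bound, first let $V$ be as in Proposition~\ref{prop:big}. Siu's criterion says that $P-Q$ is big if $P$ and $Q$ are nef with $P^n>nP^{n-1}\cdot Q$. As $M^n>0$, there is a rational $\epsilon>0$ such that $M_m-\epsilon D$ is big for all large $m$. For each such $m$ we have
\[h_{M_m}(t)\geq\epsilon h_D(t)-O_m(1)\]
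on a dense open subset of $V$. Up to $O_m(1)$, the left side is $d^{-m}$ times the sum of the heights of the endpoints of the paths of length $m$ from $B(C_t)$. By~\eqref{eq:tate}, therefore,
\[\hcrit(C_t)\geq\epsilon h_D(t)-c_1(e/d)^mh(C_t)-O_m(1)\]
on that subset, with $c_1$ independent of $m$. We also have $h(C_t)\leq c_2h_D(t)+O(1)$ on $V$. Fixing $m$ large enough gives an $\epsilon'>0$ with
\begin{equation}\label{eq:lower}
\hcrit(C_t)\geq\epsilon'h(C_t)-O(1)
\end{equation}
on a dense open subset of $V$.

The non-flat locus is constructible, by Lemma~\ref{lem:connection}. Rosenlicht's theorem on generic quotients and Noetherian induction provide a constructible subset $\mathcal S$ of this locus which meets each non-flat conjugacy class in a finite, non-empty set. Every irreducible subvariety of $\mathcal S$ of positive dimension has a dense open subset with a finite cover $V$ as above. A second Noetherian induction shows that~\eqref{eq:lower} holds, with suitable constants, on all of $\mathcal S(\Qbar)$. Since $h\geq\hmod$, the proof is complete.
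\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pcf}]
If the postcritical set is finite, then the sums in~\eqref{eq:heights} for $a\in B(C)$ are $O(e^n)$. The critical height then vanishes, whether we work over $\Qbar$ or over $K$. By Lemma~\ref{lem:descent} and Theorem~\ref{th:geometric}, $C$ has a conjugate over $\Qbar$. By~\eqref{eq:lower}, its conjugates in $\mathcal S$ have bounded height. The number of these conjugates is uniformly bounded, and $\mathcal S$ is defined over a fixed number field. So they have bounded degree over any field of definition of $C$, and Northcott's theorem finishes the proof.
\end{proof}

\section{A flexible family}\label{sec:example}

The family~\eqref{eq:example} comes from a coincidence. A cubic rational function with three fixed critical points has one more critical value. As a function of its non-critical preimage, that value turns out to be a quartic with the same three fixed critical points, and no others. Explicitly, put
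\[f(x)=\frac{x^3(2-x)}{2x-1},\qquad g_t(y)=\frac{y^2\bigl(3t-(2t-1)y\bigr)}{3y+t-2},\qquad A_t=\{0,1,\infty,t\}.\]
We have $f^{-1}\{0,1,\infty\}=\{-1,0,\frac12,1,2,\infty\}$, and for $t$ outside this set $g_t$ has degree~$3$.

\begin{lemma}\label{lem:identity}
Suppose that $f(t)\notin\{0,1,\infty\}$.
\begin{enumerate}
\item Both $f$ and $g_t$ fix $0$, $1$, and $\infty$, with local degrees $3$ and $2$ respectively.
\item We have $g_t(t)=f(t)$ and $g_t'(t)=\frac34f'(t)\neq0$.
\item All critical values of $f$ and of $g_t$ lie in $A_{f(t)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiation gives
\[f'(x)=-\frac{6x^2(x-1)^2}{(2x-1)^2},\qquad g_t'(y)=-\frac{6y(y-1)\bigl((2t-1)y+t(t-2)\bigr)}{(3y+t-2)^2}.\]
The only critical point of either map outside $\{0,1,\infty\}$ is the point $y_0=t(2-t)/(2t-1)$ for $g_t$. Substituting, we find
\[g_t(y_0)=g_t(t)=\frac{t^3(2-t)}{2t-1},\qquad g_t'(t)=-\frac{9t^2(t-1)^2}{2(2t-1)^2}.\]
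All three claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:example}]
Fix $n\geq1$, write $t_j=f^j(t)$ for the iterates of $t$, and assume that $t_n\notin\{0,1,\infty\}$. Let $C_t$ be the correspondence
\[G_t(y)=f^n(x),\qquad G_t=g_{t_{n-1}}\circ\cdots\circ g_{t_0}.\]
For $n=1$ this is~\eqref{eq:example}. It has bidegree $(4^n,3^n)$. On each component the projections have degrees in the ratio $4^n:3^n$, so $C_t$ is irreducible.

By Lemma~\ref{lem:identity}, the maps $G_t$ and $f^n$ agree on $A_t$, and all of their critical values lie in $A_{t_n}=G_t(A_t)$. If $a$ is a critical point of $C_t$, then $f^n(a)$ is one of these critical values, and so equals $G_t(b)$ for some $b\in A_t$. The path $a\to b\to b\to\cdots$ is preperiodic. Thus $C_t$ is PCC.

Suppose that $C_t$ is flat, so that $y^*q=\kappa x^*q$ for a differential $q$ of weight $N\geq1$. The edge $0\to0$ has $r_x=2^n$ and $r_y=3^n$. Comparing orders there shows that $q$ has a pole of order $N$ at $0$, and comparing leading terms gives $\kappa=(3/2)^{nN}$. The edge $t\to t$ is unramified, with multiplier $(4/3)^n$. It gives $\kappa=(4/3)^{nj}$, where $j=N+\operatorname{ord}_t(q)$. But $3/2$ and $4/3$ are multiplicatively independent, so $C_t$ is not flat.

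On the other hand, every Latt\`es example $g_1(y)=f_1(x)$ in the sense of~\cite{ingram} is flat. By definition there are an elliptic curve $E$, a non-constant $\pi:E\to\PP^1$, and morphisms $\phi,\psi:E\to E$ with $f_1\circ\pi=\pi\circ\phi$ and $g_1\circ\pi=\pi\circ\psi$. The Latt\`es map $f_1$ is a quotient of an affine map by a finite cyclic group~\cite[Theorem~3.1]{milnor}, so $f_1^*q$ is proportional to $q$ for some $q$ of weight $N\geq1$. Let $\omega$ be an invariant form on $E$. The function $u=\pi^*q/\omega^N$ is proportional to $u\circ\phi$, and $\deg\phi>1$, so $u$ is constant. Hence $g_1^*q$ is also proportional to $q$, and $q$ witnesses flatness.

Finally, $C_t$ has at most $4^n+3^n$ fixed points, and $t$ is a cross-ratio of four of them. Each conjugacy class therefore occurs for only finitely many $t$, and the family is not isotrivial. The fixed points of any conjugate $C'$ of $C_t$ have height at most $h(C')+O(1)$, so $h(t)=O(\hmod(C_t)+1)$. Thus $\hmod(C_t)$ is unbounded for $t\in\QQ$.
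\end{proof}

\begin{remark}
Conjecture~1.5 of~\cite{ingram} is phrased in terms of the quotient $\mathcal M_{d,e}$ of the affine variety of pairs $(f,g)$ by $\operatorname{PGL}_2^2$. A correspondence preserved by a one-parameter group has only components of bidegree $(1,1)$. So for $d>e$ all stabilizers are finite, all orbits are closed, and the quotient separates them. The family~\eqref{eq:example} thus gives infinitely many non-Latt\`es PCC points of $\mathcal M_{4,3}(\QQ)$, and these have unbounded height with respect to every ample class.
\end{remark}

\begin{remark}
The correspondences $C_t$ are primitive, so by Theorem~\ref{th:mcmullen} some of their multipliers vary with $t$. For rational functions, by contrast, a postcritically finite family has constant multipliers, and the height bound of~\cite{bijl} rests on the arithmetic form of this fact. It is this implication which fails for PCC correspondences.
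\end{remark}

\end{document}
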